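\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\setlist[enumerate]{label=\textup{(\roman*)}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Decomposing complete hypergraphs of large uniformity into wreaths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical theorem of Baranyai partitions the $k$-subsets of an $n$-set into perfect matchings whenever $k$ divides $n$. In the 1970s, Baranyai and Katona conjectured that for arbitrary $n$ and $k$ there is a partition into wreaths; for coprime $n$ and $k$, these are tight Hamilton cycles. Very recently, this was confirmed for fixed $k$ and large $n$.

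We prove the wreath conjecture whenever $n^\gamma\le k\le n-n^\gamma$, where $\gamma>0$ is arbitrary and $n$ is large in terms of $\gamma$. Thus it holds for all but $n^{o(1)}$ of the possible values of $k$.

In the same range, provided $k\ne n/2$, we also obtain the conjecture of Bailey and Stevens on decompositions into tight Hamilton cycles.
\end{abstract}

\maketitle

\section{Introduction}

The study of decompositions into spanning subgraphs goes back to the nineteenth century, when Walecki decomposed complete graphs of odd order into Hamilton cycles. For hypergraphs, the model result is Baranyai's theorem~\cite{Bar}: if $k$ divides $n$, then the complete $k$-graph $K_n^{(k)}$ decomposes into perfect matchings. It holds for every $k$. In contrast, the modern theory of designs~\cite{Kee,GKLO} needs $n$ to be very large compared with $k$.

We recall some terminology. Given a cyclic ordering of $[n]$, the $n$ sets of $k$ consecutive vertices form a \emph{(tight) Hamilton cycle}. Keeping only every $g$-th of these sets, where $g=\gcd(n,k)$, gives a \emph{wreath}. So a wreath is a perfect matching if $k\mid n$ and a Hamilton cycle if $g=1$. The \emph{wreath conjecture} of Baranyai and Katona (see~\cite{Kat,PT}) asserts that $K_n^{(k)}$ always decomposes into wreaths. Bailey and Stevens~\cite{BS} conjectured that, apart from degenerate cases, it decomposes into Hamilton cycles whenever $n\mid\binom nk$.

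For fixed $k$, approximate Hamilton decompositions were found in quasirandom hypergraphs~\cite{FKL,BF,EJ}, and by Joos, K\"uhn, and Sch\"ulke~\cite{JKS} under a Dirac-type condition. The latter authors pointed out that exact decompositions were unknown even for cliques. Both conjectures have now been proved for fixed $k$ and $n\ge n_0(k)$ by Fan and Lu~\cite{FL}, by Lang, Piga, and Sanhueza-Matamala~\cite{LPS}, and by Bahmanian~\cite{Bah}; according to~\cite{LPS}, Keevash and Staden obtained similar results. At the other extreme, the case $n=2k+1$ follows from a bijection of M\"utze, Standke, and Wiechert~\cite{MSW}. For coprime $n$ and $k$ with $\min\{k,n-k\}$ linear in $n$, we know of no earlier case except $n=2k\pm1$.

We settle the wreath conjecture for almost all pairs $(n,k)$.

\begin{theorem}\label{thm:wreath}
For all $\gamma>0$, there exists $n_0$ such that $K_n^{(k)}$ has a decomposition into wreaths whenever $n\ge n_0$ and $n^\gamma\le k\le n-n^\gamma$.
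\end{theorem}

We also determine the largest size of a packing of Hamilton cycles. When $n\mid\binom nk$, this is the conjecture of Bailey and Stevens.

\begin{theorem}\label{thm:ham}
For all $\gamma>0$, there exists $n_0$ such that $K_n^{(k)}$ contains $\lfloor\binom nk/n\rfloor$ edge-disjoint Hamilton cycles whenever $n\ge n_0$, $n^\gamma\le k\le n-n^\gamma$, and $k\ne n/2$.
\end{theorem}

Both statements are consequences of our main result.

\begin{theorem}\label{thm:main}
For all $\gamma>0$, there exists $n_0$ such that the following holds for $n\ge n_0$ and $n^\gamma\le k\le n/2-1$. Suppose $F$ is a set of edges of one Hamilton cycle, all vertices have the same degree in $F$, and $n\mid\binom nk-|F|$. Then $K_n^{(k)}-F$ has a decomposition into Hamilton cycles.
\end{theorem}

To deduce Theorems~\ref{thm:wreath} and~\ref{thm:ham}, we may pass to complements and assume $k\le n/2$. For $n=2k$, wreaths are complementary pairs. For $n=2k+1$, the disjointness graph on the $k$-sets has a spanning collection of vertex-disjoint cycles of length $n$ by~\cite[Theorem~4]{MSW}. Each edge of such an odd cycle misses one element, and every element is missed, hence exactly once; it follows that the cycle is a wreath. In the remaining cases we argue as in~\cite{LPS,Bah}. A Hamilton cycle splits into $g$ wreaths, each of which is regular with $n/g$ edges, and $n/g$ divides $\binom nk$. So we may take $F$ to be a union of fewer than $g$ wreaths.

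We prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. The proof does not use the results for fixed $k$.

\section{Proof sketch of Theorem~\ref{thm:main}}

We seek a perfect matching in an $n$-uniform hypergraph whose vertices are the $k$-sets. A random family of $k$-sets of density much less than $1/n$ typically contains no Hamilton cycle, so we cannot expect a nibble~\cite{Rod} to leave less than this. Our absorbers, however, cost a large power of $n$ per absorbed set. We bridge this gap in three steps, described in Sections~\ref{sec:stages}--\ref{sec:round}.

First, we construct a fractional decomposition that is ordered in stages. We colour the vertices and classify $k$-sets by their colour counts modulo a large number $W$. A cycle whose colours come in long runs only uses sets in which almost all counts are divisible by $W$. These sets form a very sparse family that still contains many cycles. Each stage finishes one class of sets, using cycles that meet this class in isolated places and otherwise lie in later classes. In the end only a sparse family $X$ remains. This is inspired by the vortices of iterative absorption~\cite{GKLO}, with congruences in place of vertex subsets.

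Second, we build an absorber for all divisible subfamilies of $X$. As in refined absorption~\cite{DP}, we first split such a family into small divisible parts from a fixed list, here by means of a routing network. Each part has a private absorber in the spirit of the transformers in~\cite{BKLO}. The basic operation is the exchange of two adjacent vertices of a cycle. We also correct weights by biased exchanges, an idea that appears in~\cite{FL}.

Third, we round the fractional decomposition by a random greedy process. The weights of all later stages adapt to the choices already made and remain exact martingales. This keeps errors from growing as the available family shrinks.

\section{Preliminaries}

\subsection{Notation}
From now on, $\gamma\in(0,1)$ is fixed, $n$ is large, and $n^\gamma\le k\le n/2-1$. Let $V=\binom{[n]}k$, $N=|V|$, and
\[
\eps=\frac{\gamma^2}{1000},\quad W=\lceil e^{\log^{0.9}n}\rceil,\quad m=\lceil\log^{0.2}n\rceil,\quad \lambda=\lceil k\log^2n\rceil,\quad \theta=\frac{k^{0.1}}{kn}.
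\]
Implicit constants may depend on $\gamma$ and on the implicit constants in the hypotheses. A quantity is \emph{negligible} if it is smaller than every fixed power of $1/n$. Note that $W^{O(1)}=n^{o(1)}$, that $O(1)^m=W^{o(1)}$, and that $W^{-m}$ and $N^{O(1)}e^{-\lambda}$ are negligible. We write $A+a$ for $A\cup\{a\}$.

A \emph{cycle} is a bijection $C\colon\ZZ_n\to[n]$. The \emph{cut} $x$ lies between the positions $x$ and $x+1$. The \emph{window} $C_x=\{C(x+1),\dots,C(x+k)\}$ has \emph{back cut} $x$ and \emph{front cut} $x+k$. We also view $C$ as the family of its windows. A subfamily of $V$ is \emph{decomposable} if it is a disjoint union of cycles, and \emph{divisible} if all vertex degrees equal the same multiple of $k$.

For $f\colon V\to\mathbb R$ and $Y\subseteq V$, let $f(Y)=\sum_{S\in Y}f(S)$. We use the same convention for matrices indexed by $V$, and compare matrices entrywise. We call $f$ \emph{regular} if $\sum_{S\ni v}f(S)$ does not depend on $v\in[n]$. For a measure $\nu$ on cycles, $\hat\nu(S)$ and $\nu(S,T)$ denote the weight of the cycles containing $S$, and both $S$ and $T$, respectively. The \emph{load} $\hat\nu$ is regular.

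We use the metric $d(S,T)=\min\{|S\triangle T|,n-|S\triangle T|\}$ on $V$; distinct sets have distance at least~$2$. Let $d_i=d(C_0,C_i)$. For $D\le\sqrt k$, a ball of radius $D$ contains at most $n^{D+1}$ sets and $O(D)$ windows of any cycle, and at most $D+3$ values of $i$ have $d_i=D$. A family is \emph{scattered} if it has at most $n^{10}$ members, and at most $W^{200}$ in each ball of radius $W^{20}$. Cycles are scattered.

For a uniformly random cycle, let $P_i(S,T)=\PP[C_i=T\mid C_0=S]$ and $P=\sum_{i\ne0}P_i$. The matrices $P_i$ are symmetric and stochastic, commute, and preserve regularity. Every non-negative matrix whose entries depend only on $|S\cap T|$ is a non-negative combination of them. Each row of $P_i$ is uniform on $\binom kq\binom{n-k}q$ sets, where $q=|C_0\setminus C_i|$. As $n\ge2k+2$, this gives
\begin{equation}\label{eq:entries}
P_i\le\min\{10/(kn),2^{-d_i/2}\}\ \text{ for }i\ne0,\qquad P(S,T)\ge n^{-d(S,T)}\ \text{ for }S\ne T.
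\end{equation}
We call $i$ \emph{far} if $d_i\ge W^{20}$ and \emph{near} otherwise, and set $\|f\|_\far=\max_{i\text{ far}}\|P_i|f|\|_\infty$. The mean of $|f|$ is at most $\|f\|_\far$.

\subsection{Concentration inequalities}
Besides Chernoff's inequality for binomial and hypergeometric variables, we need the next two lemmas. The first is used in discrete time and for jump processes with bounded rates.

\begin{lemma}\label{lem:mart}
\begin{enumerate}
\item \textup{(Freedman~\cite{Fre}; see~\cite{vdG} for continuous time.)} A martingale with jumps at most $b$ and predictable quadratic variation at most $v$ ever moves by $x$ from its initial value with probability at most $2\exp(-x^2/(2v+2bx))$.
\item Suppose a process starts at $0$ and increases by adapted jumps of size at most $b$. With probability at least $1-e^{-\lambda}$, it never exceeds twice its compensator plus $b\lambda$.
\end{enumerate}
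\end{lemma}

Part (ii) follows from the usual exponential supermartingale, since $e^x-1\le2x$ on $[0,1]$.

\begin{lemma}\label{lem:restr}
Suppose $U$ contains each set of $V$ independently with probability $p$. Let $Z=\sum_\alpha a_\alpha p^{-|Y_\alpha|}\one[Y_\alpha\subseteq U]$, where $a_\alpha\ge0$ and $|Y_\alpha|\le n$. Then, for integers $h\ge1$ and $x>0$,
\[
\EE Z^h\le\Big(\max_{|Y|\le hn}\sum_\alpha a_\alpha p^{-|Y_\alpha\cap Y|}\Big)^h\quad\text{and}\quad\PP[Z\le\EE Z-x]\le e^{-x^2/(2\Delta)},
\]
where $\Delta$ is the sum of $a_\alpha a_\beta p^{-|Y_\alpha\cap Y_\beta|}$ over all $(\alpha,\beta)$ with $Y_\alpha\cap Y_\beta\ne\emptyset$.
\end{lemma}

The first bound follows by expanding $Z^h$ and summing over one index at a time, as in~\cite{JOR}. The second is Janson's inequality~\cite{Jan}, with weights obtained by repeating sets and scaling.

\subsection{Products of transition matrices}
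For parameters $\Lambda=\exp(W^{O(1)})$ and $H=W^{O(1)}$, let
\[
\bar P(S,T)=\min\{n^{\eps d(S,T)},\Lambda\}P(S,T)\quad\text{and}\quad G=(\Id+H\bar P)^H-\Id .
\]
We fix $\Lambda$ in Section~\ref{sec:proof}, whereas $H$ may be chosen anew in each application.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item If $h\le H$ and $i_1,\dots,i_h\ne0$ have total length $\ell=\sum_jd_{i_j}$, then $P_{i_1}\cdots P_{i_h}\le\max\{k^{-\ell/3},2^{-k^{1/20}/2}\}$.
\item We have $G\le k^{1/20}/(kn)$ and $G(S,T)\le\max\{k^{-d(S,T)/5},2^{-k^{1/30}}\}$. In particular, $G(S,Y)\le\theta$ for all scattered $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $d_{i_j}\ge k^{1/20}$, then (i) follows from~\eqref{eq:entries}. Otherwise $\ell\le k^{0.1}$. Up to complementations, the corresponding walk flips the membership of $\ell$ elements, each chosen uniformly from at least $k/2$ options. To reach a given set, the elements flipped an odd number of times must form a prescribed set $Z$ with $|Z|\le\ell$. Then at least $\ell/2$ flips concern an element that lies in $Z$ or was flipped before. This has probability at most $2^\ell(4\ell/k)^{\ell/2}\le k^{-\ell/3}$.

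For (ii), expand $G\le\sum_{h=1}^HH^{2h}\bar P^h$ into such products. Those with some $d_{i_j}\ge k^{1/20}$ contribute at most $(H^2n\Lambda)^{H+1}2^{-k^{1/20}/2}$. At most $6^\ell$ of the others have total length $\ell$. Each has coefficient at most $(H^2n^\eps)^\ell$, has entries at most $\min\{10/(kn),k^{-\ell/3}\}$, and vanishes at $(S,T)$ if $\ell<d(S,T)$. For the first claim, use the first entry bound when $\ell\le10/\gamma$ and the second otherwise. For the second claim, use the second bound throughout.
\end{proof}

\subsection{Cycles with a prescribed pattern}
A \emph{colouring} is a map $\chi\colon[n]\to\{0,\dots,m\}$ in which each colour $h\in[m]$ occurs $n_h=W\lfloor n/W^3\rfloor$ times. The \emph{pattern} of $C$ is $\chi\circ C$. A pattern is \emph{dense} if every colour occupies at least a $W^{-3}$-fraction of every interval of length at least $W^4$.

Greedily choose $I\subseteq\ZZ_n$ with $|I|\ge n/W^{21}$ such that the difference of any two distinct elements is at least $W^{20}$ away from $0,\pm k,\pm2k$. All these differences are far.

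\begin{lemma}\label{lem:spread}
Suppose $C$ is uniformly random among all cycles, or among all cycles with a given dense pattern. Let $1\le K\le W^{O(1)}$, $0\le q=O(1)$, $|Y|\le n^{O(1)}$, and $x\in\ZZ_n$. Let $h'$ count the $z\in I$ with $C_z\in Y$ and $d_{z-x}\ge W^{20}/2$, and let $\Psi=K^{|C\cap Y|}n^{qh'}$. Then, for all possible conditions with $S\ne T$,
\begin{enumerate}
\item $\EE[\Psi\mid C_x=S]\le W^{O(1)}$;
\item $\EE[\Psi\one[T\in C]\mid C_x=S]\le n^{2\eps d(S,T)/3}P(S,T)$;
\item $\EE[\Psi\mid C_x=S,\,C_{x'}=T]\le\exp(W^{O(1)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cuts of the given windows divide $\ZZ_n$ into at most four closed arcs. Fix $B\ge W^4$ and $L\le W^{20}$, and call an arc \emph{long} if its length is at least $4B$. Let $H_L$ be the largest number of windows in $Y$ that have a cut in a long arc and whose positions are pairwise at least $L$ apart. We claim that for $h\ge2$,
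\begin{equation}\label{eq:hits}
\PP[H_L\ge16h]\le16(n|Y|)^h(LW^3/B)^{L(h-1)}.
\end{equation}
Indeed, among $16h$ such windows there are $h$ whose front cuts, or whose back cuts, lie in the same half of one long arc. Fix their positions and values. The differences of consecutive ones prescribe the contents of $h-1$ disjoint intervals of length at least $L$ in this half. Select $L$ positions in each interval, and expose all positions except these and the other half of the arc. Now expose the selected positions one at a time. Each has at least $B/W^3$ equally likely values, which proves~\eqref{eq:hits}.

For (i), take $B=n/8$. Every window has a cut in the long arc complementary to $C_x$, so $|C\cap Y|\le L(H_L+1)$. If $L$ is a large constant, then~\eqref{eq:hits} is at most $n^{-h}$, and hence $\EE K^{2|C\cap Y|}\le W^{O(1)}$. Now let $L=\lceil\log^2n\rceil$. Then $\PP[h'\ge16h]\le n^{-h\log n}$ for $h\ge2$. Moreover, a window counted by $h'$ splits the complement of $S$ into two parts of size at least $L$, one of which contains an interval of length $n/8$. The same exposure shows that $\PP[h'\ge1]$ is negligible. Thus $\EE n^{2qh'}\le2$, and (i) follows by the Cauchy--Schwarz inequality.

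For (ii), let $d=d(S,T)$. The set $T$ is determined either by $S\setminus T$ and $T\setminus S$ or by $S\cap T$ and $[n]\setminus(S\cup T)$, and one of these pairs has total size $d$. In a set where every colour has density at least $W^{-3}$, a random $b$-subset has any given feasible colour counts with probability at least $(eW^3)^{-b}$. Hence $\PP[T\in C\mid C_x=S]\le W^{4d}P(S,T)$. H\"older's inequality and (i) bound the expectation in (ii) by $W^{O(1)}(W^{4d}P(S,T))^{1-\eps/2}$, and we conclude by~\eqref{eq:entries}.

For (iii), assume $K\ge W$ and take $B=K^{1000}W^4$ and $L=\lceil\log^2n\rceil$. At most $17B$ windows have no cut in a long arc, so $\Psi\le n^{O(B)}K^{2LH_L}$. Since~\eqref{eq:hits} is at most $K^{-400Lh}$, the expectation is $n^{O(B)}$.
\end{proof}

\subsection{Switches}
A \emph{switch} is a tuple $\sigma=(A,a,b,B)$, where $A,B$ are disjoint $(k-1)$-sets and $a,b\notin A\cup B$ are distinct. We identify it with the function $\one_{A+a}+\one_{B+b}-\one_{A+b}-\one_{B+a}$ on $V$. If a cycle reads $A\,a\,b\,B$, then exchanging $a$ and $b$ subtracts $\sigma$ from its indicator function. A \emph{square} $(Q,a,b,u,v)$, with $|Q|=k-2$ and distinct $a,b,u,v\notin Q$, is identified with
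\[
\one_{Q+a+u}-\one_{Q+b+u}-\one_{Q+a+v}+\one_{Q+b+v}.
\]
It is the difference of the switches $(Q+u,a,b,B)$ and $(Q+v,a,b,B)$ for any admissible $B$.

Let $\|f\|_*$ be the least $\beta$ such that $f=\text{const}+\beta N\,\EE[c(\sigma)\sigma]$ for some function $c$ with $|c|\le1$, where $\sigma$ is a uniformly random switch. This is a seminorm, possibly infinite. Choosing $B$ at random for squares, we see the following. If a random switch or square $\sigma$, possibly defined only on some event, takes each value with at most $D$ times the uniform probability, and $\xi$ is any random variable with $|\xi|\le1$, then
\begin{equation}\label{eq:cost}
\|N\,\EE[\xi\sigma]\|_*\le2D.
\end{equation}

\begin{lemma}\label{lem:tilt}
Suppose $f$ has mean $\beta>0$ and $\|f\|_*\le\beta/10$. Then $f=\hat\nu$ for a measure $\nu$ such that for all $S\ne T$, $K\ge1$, and $Y\subseteq V$,
\[
\sum_{C\ni S,T}\nu(C)K^{|C\cap Y|}\le4\beta\,\EE\big[\one[T\in C]K^{|C\cap Y^+|}\bigm|C_0=S\big].
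\]
Here $C$ is uniformly random on the right, and $Y^+$ is the set of points within distance $2$ of $Y$.
\end{lemma}

\begin{proof}
Choose a set $Z$ of at least $n/5$ cuts, no two of which differ by $1$ or $k$. Write $f=\beta+\frac{\beta N|Z|}{2n}\EE[c(\sigma)\sigma]$ with $|c|\le1$. Take a uniformly random cycle. At each cut of $Z$ it defines a switch $\sigma$, and we exchange the two adjacent vertices with probability $(1-c(\sigma))/2$. Each window is affected by at most one exchange. So the resulting law, scaled to mass $\beta N/n$, has load $f$.

Given two positions, perform only the exchanges that affect their windows. This cycle has at most four times the uniform probability of taking any value, and each of its windows is within distance $2$ of the final one. The inequality follows.
\end{proof}

\section{Fractional cycles in stages}\label{sec:stages}

In this section we construct the weights that push the uncovered sets into a sparse family.

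\subsection{Classes of sets}
The \emph{type} of $S$ with respect to a colouring is $y\in\ZZ^m$, where $y_h$ counts the elements of colour $h$. Let $\pi(y)$ be the proportion of sets of type $y$. Let $\Omega_r$ consist of the types with $|y_h-kn_h/n|\le rk/W^{10}$ for all $h$. Within $\Omega_{W^2}$, changing one coordinate by $1$ changes $\pi$ by a factor $1+O(W^{-5})$. Hence
\begin{equation}\label{eq:smooth}
\pi(y')=(1+o(1))\pi(y)\quad\text{if }y,y'\in\Omega_{W^2}\text{ and }\|y-y'\|_\infty\le1000W.
\end{equation}
By Chernoff's inequality and the union bound, we can fix $W^{21}$ colourings such that every $S\in V$ has a type in $\Omega_1$ for at least one of them.

A type is a \emph{core type} if at most three coordinates are non-zero modulo $W$. For any other type, let $j$ be the index of the fourth such coordinate. Let $0<r_1\le r_2\le r_3\le r_4<W$ be the residues of the first four such coordinates, sorted by size, and let $\Phi=r_4+r_3-r_2-r_1$. Note that $\Phi$ is invariant under negating the residues. Group these types into classes $\cD_1,\dots,\cD_{l_\star}$ according to $(j,\Phi)$, in lexicographic order; then $l_\star\le3mW$. Let $\cD_{l_\star+1}$ be the class of core types, for which we set $j=m$.

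Let $X_0$ be the family of sets that have a core type in $\Omega_{W^2}$ for one of our colourings, and let $\varphi=\sum_{i\text{ near}}P_i\one_{X_0}$.

\begin{lemma}\label{lem:core}
The quantities $\|\one_{X_0}\|_\far$, $\|\varphi\|_\far$, and $|X_0|/N$ are negligible.
\end{lemma}

\begin{proof}
It suffices to treat the first, and one colouring. Let $T$ have law $P_i(S,\cdot)$ with $i$ far, and let $q=|S\setminus T|$, so that $q,n-k-q\ge W^{20}/2$. We may assume that $T$ can have a type in $\Omega_{W^2}$. Instead, include the elements of $S$ independently with probability $1-q/k$ and the others with probability $q/(n-k)$. Then $T$ is this random set conditioned on an event of probability at least $(n+1)^{-2}$, and the colour counts of the new set are independent.

Each count has variance at least $W^{13}$. This is clear if at least $n/W^6$ elements of the colour lie outside $S$. Otherwise at least $n/(2W^2)$ of them lie in $S$, and the assumption on the type forces $k-q\ge W^{20}$, which again suffices. Being unimodal, each count is divisible by $W$ with probability at most $2/W$. So $T$ has a core type with probability at most $(n+1)^2m^3(2/W)^{m-3}$.
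\end{proof}

\subsection{Rearranging patterns}
Fix a colouring and a class $\cD_l$ with index $j$. A \emph{counting function} of a pattern $\omega$ is a map $z\colon\ZZ\to\ZZ^m$ with $z_h(x)-z_h(x-1)=\one[\omega(x)=h]$. The window at $x$ has type $y(x)=z(x+k)-z(x)$. We call $\omega$ \emph{good} if all $y(x)$ lie in $\Omega_{l+1/2}$ and each interval of length $100W^3$ contains each colour $h\in[m]$ between $90W$ and $110W$ times. A position $x\in I$ is \emph{clear} if the $3W$ positions on either side of the cuts $x$ and $x+k$ have colour~$0$.

\begin{lemma}\label{lem:rearr}
Suppose $\omega$ is good and $I'\subseteq I$ consists of clear positions. For $x\in I'$, suppose $y^x\in\cD_l$ satisfies $\lfloor y^x_h/W\rfloor=\lfloor y_h(x)/W\rfloor$ for $h\le j$ and $y_h^x=y_h(x)$ for $h>j$. Then there is a dense pattern with a counting function $z'$ such that
\begin{enumerate}
\item $|z'_h-z_h|\le230W$ for $h\le j$, and $z'_h=z_h$ for $h>j$;
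\item the window at $x$ has type $y^x$ for all $x\in I'$;
\item every other window has a type in $\Omega_{l+1}$ that is a core type or lies in a later class.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $\ZZ_n$ into cells of lengths between $100W^3$ and $200W^3$ such that the cuts $x$ and $x+k$ are cell boundaries for all $x\in I'$. For $x\in I'$, let $r_h,\bar r_h\in[0,W)$ be the residues of $y_h^x$ and $-y_h^x$. Choose distinct colours $a,b,b',c\in[j]$ that include all $h\le j$ with $r_h\ne0$, such that $r_b,r_{b'}\ge r_a,r_c$.

For $h\le j$, prescribe $z_h'=W\lfloor z_h/W\rfloor$ at the cell boundaries, with two exceptions. At $x\in I'$ we further subtract $r_h$ if $h\in\{b',c\}$, and at $x+k$ we take $z'_h(x)+y_h^x$. These values differ from $z_h$ by at most $3W$, so each cell is to receive each colour $h\in[j]$ between $84W$ and $226W$ times. Around the cuts $x$ and $x+k$, indicated by bars, we write the words
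\[
c^{\bar r_c}\,(b')^{\bar r_{b'}}\mid0^W\,c^{r_c}\,(b')^{r_{b'}}\qquad\text{and}\qquad b^{r_b}\,a^{r_a}\,0^W\mid b^{\bar r_b}\,a^{\bar r_a},
\]
and call their ranges the two \emph{zones} of $x$. In each cell, the number of letters still required of each colour $h\in[j]$ is a multiple of $W$. Place them in increasing order of colour outside the zones, at positions that $\omega$ colours with $0,\dots,j$. Keep all colours larger than $j$ and fill the rest with $0$. The new pattern is dense and satisfies (i) and (ii), and all its types lie in $\Omega_{l+1}$.

Among $z'_1,\dots,z'_j$, at most one is non-zero modulo $W$ at a cut outside the zones, and at most two are at a cut in a zone. Suppose that a window whose position is not in $I'$ has at least four non-zero residues among its first $j$ coordinates. Then both its cuts lie in zones, and by the choice of $I$ these are the two zones of one $x\in I'$. Thus the window or its complement is the interval from $x+i$ to $x+k+i'$, where $i\le i'$ and $(i,i')\ne(0,0)$. As $W\mid n_h$, its residues are those of $\pm(z'(x+k+i')-z'(x+i))$.

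All of $r_a,r_b,r_{b'},r_c$ must be non-zero, so $\cD_l$ is not the core class. Since the residues of $b$ and $b'$ are non-zero, we have $-\bar r_{b'}<i\le i'<\bar r_b$. Up to a common sign, the four residues are therefore
\[
r_a,\quad r_c,\quad r_b+\max\{i',0\},\quad r_{b'}+\max\{-i,0\}.
\]
At least one of the maxima is positive. So the window has the same index $j$ and a larger value of~$\Phi$, which proves (iii).
\end{proof}

\subsection{The stages}
A \emph{marked measure} is a measure on cycles that carry a set of marked positions in $I$; the windows at these positions are \emph{marked}. It is declared to be of the \emph{first} or the \emph{second kind}, and in the latter case each cycle has at most one mark. If $C$ has $h$ marked windows in $Y$, let $\phi_Y(C)=n^{2\max\{h-1,0\}}$ for the first kind and $\phi_Y(C)=n^h$ for the second. We call $\nu$ \emph{$(K,c_0)$-spread} if
\begin{equation}\label{eq:spread}
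\sum_{C\ni S,T}\nu(C)K^{|C\cap Y|}\phi_Y(C)\le\bar P(S,T)\qquad\text{for all }S\ne T\text{ and }Y\ni S\text{ with }|Y|\le n^{c_0}.
\end{equation}

Let $\eta=W^{-c}$, where $c$ is a constant chosen below. Each of the following marked measures is called a \emph{stage}. It comes in two versions, with $I_0=I$ (first kind) and with $I_0=\{x_0\}$ for a fixed $x_0\in I$ (second kind).

An \emph{initial stage} is the uniform measure of mass $\eta N/n$ with all of $I_0$ marked. Every set is a \emph{target} of it.

Given a colouring and a class $\cD_l$ with index $j$, take a uniformly random pattern $\omega$. For each $x\in I_0$, obtain $y^x$ from $y(x)$ by replacing the residues of the first $j$ coordinates with a uniformly random vector of residues having at most four non-zero entries. If $\omega$ is good, mark those clear $x\in I_0$ with $y^x\in\cD_l\cap\Omega_l$, and replace $\omega$ by the pattern from Lemma~\ref{lem:rearr}. Then take a uniformly random cycle with the resulting pattern, and scale the law to mass $\eta W^{-j}N/n$. The part coming from good $\omega$ is the stage $\nu$. The remaining part is denoted by $\nu^-$; it is at most the uniform measure with load $\eta$. The \emph{targets} of $\nu$ are the sets with type in $\cD_l\cap\Omega_l$. For initial stages, let $\nu^-=0$.

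We order the stages as follows. The two initial stages come first. For each colouring in turn, the stages for $\cD_1,\dots,\cD_{l_\star}$ follow. The first kind always immediately precedes the corresponding second kind. At the end we put, for each colouring, the stage of the first kind for the core class; these are the \emph{closing stages}. There are at most $W^{23}$ stages.

\begin{lemma}\label{lem:stage}
Every stage $\nu$ has the following properties.
\begin{enumerate}
\item For all $x$ and $S$, the cycles with $C_x=S$ have weight at most $\eta W/n$.
\item Each target is marked in cycles of total weight at least $|I_0|\eta W^{-6}/n$.
\item $\nu(S,T)\le e^{W^2}P(S,T)$ for all $S\ne T$.
\item $\|\hat\nu+\hat\nu^-\|_*\le\eta W^8$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for the initial stages. For the others, a given new type arises from at most $(1001W)^j$ old types, so (i) follows from~\eqref{eq:smooth}.

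For (ii), let $y'$ be the type of a target and let $x\in I_0$. Condition on $y(x)$ being one of the $W^j$ types that can give $y^x=y'$. For any other window, the expected deviation of its type from $(kn_h/n)_h$ is that of $y(x)$ times a factor in $[-1,1]$. By Chernoff's inequality, $\omega$ is good with probability $1-o(1)$. The position $x$ is clear with probability $1-O(m/W)$, and $y^x=y'$ with probability at least $W^{-5}$. Now apply~\eqref{eq:smooth}.

For (iii), fix two positions and consider the colour counts on the four parts into which their windows divide $\ZZ_n$. The rearrangement changes these counts by $O(mW)$ in total. Such a change alters the number of pairs $(S,T)$ with these counts by a factor $n^{O(mW)}$, and there are only $n^{O(m)}$ possible counts. This gives (iii).

For (iv), let $\mathsf u_y$ be the uniform distribution on the sets of type $y$, let $\nabla_h\mathsf u_y=\mathsf u_{y+e_h}-\mathsf u_y$, and let $\zeta=z'-z$. The rearrangement of a good pattern changes the load by $\sum_x(\mathsf u_{y(x)+\zeta(x+k)-\zeta(x)}-\mathsf u_{y(x)})$. Moving in unit steps and regrouping by cuts, this equals
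\[
\sum_x\sum_{h\le j}\zeta_h(x)\big(\nabla_h\mathsf u_{y(x-k)}-\nabla_h\mathsf u_{y(x)-e_h}\big)
\]
plus, for each $x$, a signed sum of $O(m^2W^2)$ terms $\nabla_h\nabla_{h'}\mathsf u_y$. In these terms, $y$ differs from $y(x)$ by at most $500W$ in the first $j$ coordinates and not at all in the others.

The displayed bracket is, up to sign, the mean of the switch that exchanges a random element of colour $0$ in $C_{x-k}$ with a random element of colour $h$ in $C_x$, where $C$ has pattern $\omega$. Averaged over good $\omega$, this switch has $O(W^2)$ times the uniform probabilities. Similarly, $\nabla_h\nabla_{h'}\mathsf u_y$ is the mean of a square, obtained from a random set of type $y$ by exchanging two elements of colour $0$ for elements of colours $h$ and $h'$. By~\eqref{eq:smooth}, it has $O((1001W)^jW^4)$ times the uniform probabilities. Without rearrangement the load is constant, and the mass is $\eta W^{-j}N/n$. So (iv) follows from~\eqref{eq:cost}.
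\end{proof}

To make room for the absorber, we confine the stages to a sparse family $U$. Let $p=W^{-1000}$. For an initial stage let $C^\circ$ be the set of unmarked windows of $C$, and otherwise let $C^\circ=C$. Define
\[
\nu^U(C)=\nu(C)\,p^{-|C^\circ|}\,\one[C^\circ\subseteq U].
\]
For non-initial stages, only the targets in $U$ count as targets of $\nu^U$. Let $h_0=\lceil150/\gamma\rceil$.

\begin{prop}\label{prop:U}
There is a constant $c=c(\gamma)\ge400$ such that the following holds with $\eta=W^{-c}$. Suppose $K=W^{O(1)}$, $c_0=O(1)$, and $\Lambda=\exp(W^{O(1)})$ is sufficiently large. Then there is $U\subseteq V$ such that for every stage $\nu$,
\begin{enumerate}[label=\textup{(U\arabic*)}]
\item $P_i\one_U\le2p$ for all $i\ne0$;
\item $\hat\nu^U\le W^{-300}$, and $\nu^U$ is $(K,c_0)$-spread;
\item each target of $\nu^U$ is marked in cycles of total weight at least $|I_0|\eta W^{-7}/n$;
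\item $\|M(\hat\nu^U-\hat\nu)\|_\infty\le n^{-20}$ whenever $M$ is a product of $h_0$ matrices from $\{P_1,P_{k-1},P_k\}$;
\item if $\nu$ is initial, $S\in V$, and $i$ is far, then $\sum_C\nu^U(C)P_i(S,C)\varphi(C)$ is negligible, and so is the sum of $\nu^U(C)\varphi(T)$ over all $C$ and $T\ne S$ such that $S$ and $T$ are marked in $C$.
\end{enumerate}
\end{prop}

\begin{proof}
We first check that $\nu$ satisfies~\eqref{eq:spread} with $\bar P/2$ on the right, for any $W^{O(1)}$ in place of $K$ and all $Y$ of polynomial size. Condition on the pattern, the marks, and the position $x$ of $S$. At most one $z\in I$ has $d_{z-x}<W^{20}/2$. So $\phi_Y\le n^{2h'}$ in the notation of Lemma~\ref{lem:spread}, except that for the second kind we lose a further factor $n$ at $O(W^{20})$ positions $x$. Lemmas~\ref{lem:spread}(ii) and~\ref{lem:stage}(i) give the bound $W^{O(1)}n^{2\eps d(S,T)/3}P(S,T)$. Lemmas~\ref{lem:spread}(iii) and~\ref{lem:stage}(iii) give the bound $\exp(W^{O(1)})P(S,T)$. This proves the claim. Similarly, Lemma~\ref{lem:spread}(i) gives
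\begin{equation}\label{eq:load}
\sum_{C\ni S}\nu(C)p^{-2|C\cap Y|}\le\eta W^{O(1)}\le W^{-301}\qquad\text{for }|Y|\le n^{30},
\end{equation}
where the last inequality is our choice of $c$.

Now include each set in $U$ independently with probability $p$. Then (U1) holds with high probability by Chernoff's inequality. For the rest we use Lemma~\ref{lem:restr}, Markov's inequality, and the union bound. The moments of order $n^2$ and $n^{c_0+3}$, together with~\eqref{eq:load} and the claim, yield (U2).

For (U3), normalise the measure on the cycles in which a target $S$ is marked to have mass~$1$, and apply Janson's inequality to the families $C^\circ\setminus\{S\}$. By Lemma~\ref{lem:stage}(ii) and the claim, $\Delta\le W^{O(1)}\max_{C'}\bar P(S,C')\le\theta$. So half of the weight survives except with probability $e^{-1/(8\theta)}$.

For (U4), let $f$ be a row of $M$ and $Z=\sum_C\nu^U(C)f(C)$. By Lemma~\ref{lem:kernel}, $f\le n^{-100}$. For $|Y|\le n^{30}$, the cycles meeting $Y$ contribute at most $n^{-60}$ to $\sum_C\nu(C)f(C)p^{-|C\cap Y|}$, by~\eqref{eq:load}. As $\EE Z\le1$, the moment of order $n^{29}$ gives the upper tail, and Janson's inequality with $\Delta\le n^{-60}$ gives the lower tail.

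The sums in (U5) are negligible for $\nu$ in place of $\nu^U$, by Lemma~\ref{lem:core} and the choice of $I$. By the Cauchy--Schwarz inequality and~\eqref{eq:load}, they remain negligible after inserting the factor $p^{-|C\cap Y|}$ with $|Y|\le n^3$. The moment of order $n^2$ completes the proof.
\end{proof}

\section{Building the absorber}\label{sec:abs}

\subsection{Trees of switches}
The \emph{tree} of $S\in V$ is the following random structure, built in five rounds.
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item Choose $T\in V$ and $z\in[n]$ uniformly at random.
\item Randomly order the elements other than $z$ of $S\setminus T$ and of $T\setminus S$, and walk from $S$ to $T$ as follows. If the current set contains $z$, replace $z$ by the next element of $T\setminus S$. Otherwise replace the next element of $S\setminus T$ by $z$. The sets on this path are distinct.
\item For each step $A+a\to A+b$ of the path, choose a uniformly random $(k-1)$-set $A'$ avoiding $a,b$, and create $A'+a$ and $A'+b$.
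\item Transform $A$ into $A'$ by exchanging the elements of $A\setminus A'$ for those of $A'\setminus A$, in random orders. For each intermediate set $A''$, create $A''+a$ and $A''+b$.
\item For each step $Q+u\to Q+v$ in (T4), randomly split the elements outside $Q\cup\{a,b,u,v\}$ into $B$ and $B'$ with $|B|=k-1$. Form two cycles, called \emph{hosts}, reading
\[
(Q+u)\ a\ b\ B\ v\ B'\qquad\text{and}\qquad(Q+v)\ a\ b\ B\ u\ B',
\]
with all six sets ordered independently at random. If $|B'|=k$, put $v$ and $u$ after the first element of $B'$ instead. Create $B+a$ and all windows of the hosts except $Q+u+a$ and $Q+v+a$, counting $B+b$ once.
\end{enumerate}
The sets in (T1) and (T2) also count as created. Let $\Gamma(S,T')$ be the expected number of times that $T'$ is created, counting $S$ once. It depends only on $|S\cap T'|$, and $\Gamma$ has row sums at most $n^4$.

For a divisible family $R$, we build the trees of all $S\in R$ together, with two changes. In (T1), the element $z$ is common to all trees, and the sets $T$ are the windows of $|R|/n$ independent random cycles. The two families have equal degrees, so for each $a\ne z$ there are as many steps replacing $a$ by $z$ as steps replacing $z$ by $a$. We pair these steps up, and in (T3) paired steps use the same $A'$. Each single tree keeps its law.

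A \emph{piece} consists of the sets created by one choice in one round. Its \emph{anchors} are $S,T$ in (T2), $A+a,A'+a$ in (T4), and $Q+u+a$ in (T5); other pieces have no anchors. Each set anchors $O(1)$ pieces per round. Except with negligible probability, the endpoints of all walks in (T2) and (T4) differ in at least $k/5$ elements. Assuming this, and given all earlier choices, every piece has the following properties for $\log^2n\le D\le W^{25}$.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item It has $O(D)$ sets in any ball of radius $D$.
\item Each of its sets takes any given value with probability $O(1/k)$.
\item Each of its sets lies within distance $D$ of an anchor or takes any given value with probability at most $2^{-D/10}$.
\item Its sets are distinct with probability $1-o(1)$.
\end{enumerate}
For the walks, these follow from the random orders. In the first host, the elements of $Q+u$ and the $n-k-2\ge k$ elements of $B\cup B'$ are ordered uniformly at random. Every created window splits one of these two sets non-trivially. If it has distance $d$ from $Q+u+a$, it splits the second into parts of size at least $d/2-2$. The second host is symmetric, so (P1)--(P3) hold.

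For (P4), condition on $B$. Call $Q+u+a$, $B+b$, $B+v$, $B'+v$, and the sets $Q+u+g$ with $g\in B'$ \emph{rigid} for the first host, and define rigid sets for the second host symmetrically. Only $B+b$ is rigid for both. Given the other host, a non-rigid window is uniform on at least $k-1$ values. For all but $O(\log^2n)$ windows, the number of values is superpolynomial. For each of the rest, the values lie in a ball of radius $O(\log^2n)$, which contains $O(\log^2n)$ windows of the other host. This gives (P4).

\begin{lemma}\label{lem:balls}
Suppose $R$ is a single set or divisible, $|R|\le n^4$, and each ball of radius $W^{25}$ contains at most $W^{26}$ members of $R$. Except with negligible probability, each ball of radius $W^{20}$ contains at most $W^{160}$ of the sets in the trees of $R$, counted with multiplicity. This remains true if each piece is conditioned on an event of probability at least $1/2$. In particular,
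\begin{equation}\label{eq:Gamma}
\sum_{T\colon d(S,T)\le W^{20}}\Gamma(S,T)\le W^{200}.
\end{equation}
\end{lemma}

\begin{proof}
In round $r$, let $D=W^{25-r}$, and call a set of a piece \emph{outer} if its distance from the anchors exceeds $WD/2$. At most $n^{2D+O(1)}$ sets lie within distance $2D$ of the sets that exist before a given piece. By (P3), except with negligible probability no outer set is among them. Then a ball of radius $D$ contains outer sets of at most one piece. Every other piece of this round that meets it has an anchor in the concentric ball of radius $WD$. By (P1), the bound on the number of sets per ball thus grows by a factor of at most $W^{25}$ in each round.
\end{proof}

\begin{lemma}\label{lem:private}
Suppose $R$ is divisible and as in Lemma~\ref{lem:balls}. Suppose $Y\supseteq R$ has size $n^{O(1)}$ and at most $k^{0.1}$ members in each ball of radius $W^{20}$. Then there is a probabilistic construction of a scattered family $\cA_R$, disjoint from $Y$, such that $\cA_R$ and $\cA_R\cup R$ are decomposable and $\PP[T\in\cA_R]\le100\,\Gamma(R,T)$ for all $T$.
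\end{lemma}

\begin{proof}
Build the trees of $R$, conditioning each piece on consisting of distinct sets that avoid $Y$ and all earlier pieces. While the conclusion of Lemma~\ref{lem:balls} holds, (P1)--(P4) with $D=\log^2n$ show that this event has probability $1-o(1)$. Finally, condition on the absence of the negligible failures above. Every set depends on at most five pieces, so the created sets obey the stated probability bound.

Consider paired steps $A+a\to A+z$ and $\tilde A+z\to\tilde A+a$. Their two walks in (T4) and the sets $B$ in (T5) form a sequence $A=B_0,B_1,\dots,B_q=\tilde A$ in which consecutive sets are disjoint and have a host. By exchanging $a$ and $z$, this host can be \emph{off}, containing $B_{l-1}+z$ and $B_l+a$, or \emph{on}, containing $B_{l-1}+a$ and $B_l+z$. Turning all these hosts on replaces the endpoints of the two steps by their starting points and has no other net effect.

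Let $\cA_R$ be the union of all hosts in the state off. These hosts are disjoint and cover every set on the paths in (T2) except the members of $R$. In the state on, they cover the same family with the sets $T$ replaced by $R$. Together with the cycles from (T1), they decompose $\cA_R\cup R$.
\end{proof}

The trees also show that small regular errors can be corrected by switches.

\begin{lemma}\label{lem:route}
Suppose $f$ is regular. Then $\|f\|_*\le W^{201}\|f\|_\infty+n^9\|f\|_\far$. Moreover, if $\|Mf\|_\infty\le n^{-20}$ for all $M$ as in \textup{(U4)}, then $\|f\|_*=O(\|f\|_\infty+n^{-10})$.
\end{lemma}

\begin{proof}
Subtracting the mean at most doubles both norms on the right. So assume that $f$ has mean zero, and hence that all its degrees vanish. In the tree of $S$,
\[
\one_S-\one_T=\sum_{\text{steps}}(\one_{A'+a}-\one_{A'+b})+\text{a signed sum of the squares in (T5)}.
\]
Take expectations, multiply by $f(S)$, and sum over $S$. The terms $\one_T$ cancel. By symmetry, the expected number of steps replacing $a$ by $b$, minus that of steps replacing $b$ by $a$, is a fixed multiple of $\one[a\in S]-\one[b\in S]$. So the terms with $A'$ cancel as well. Thus $f$ is a combination of squares, in which $\sigma$ has coefficient at most $\sum_S|f(S)|t(S,\sigma)$ in absolute value. Here $t(S,\sigma)$ is the expected number of occurrences of $\sigma$.

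Let $q\le n^4N$ be the number of squares, and let $T_\sigma=Q+a+u$. Then $\sum_{\sigma\colon T_\sigma=T}t(S,\sigma)\le2\Gamma(S,T)$. The sum of $t(S,\sigma)$ over $S$ with $d(S,T_\sigma)<W^{20}$ does not depend on $\sigma$, so it is at most $2W^{200}N/q$ by~\eqref{eq:Gamma}. The other $S$ contribute at most $2n^4\|f\|_\far$ to the coefficient. The first claim follows from~\eqref{eq:cost}.

For the second, let $B=P_1+P_{k-1}-P_k$. For every function $g$, we have $(\Id-B)g=\frac N4\EE[\langle g,\sigma\rangle\sigma]$ with $\sigma$ a uniformly random switch, so $\|(\Id-B)g\|_*\le\|g\|_\infty$. Write $f=(\Id-B)\sum_{h<h_0}B^hf+B^{h_0}f$ and apply the first claim to the last term.
\end{proof}

\subsection{The absorbing structure}
A \emph{test} is a function $f\ge0$ on $V$ with $f(V)\le n^{O(1)}$ that is \emph{flat}, meaning $f\le n^{-100}$, or \emph{centred}, meaning $f\le W^{O(1)}\bar P(S,\cdot)$ for some $S$. Let $\beta_f=n^{-50}$ in the first case and $\beta_f=n^{-1/2}$ in the second.

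\begin{prop}\label{prop:abs}
Suppose $U$ satisfies \textup{(U1)}, let $X=U\cap X_0$, and suppose at most $N^2$ tests are given. Then there are a cycle $C^*$ and a family $\cA$ such that $X$, $C^*$, and $\cA$ are pairwise disjoint and
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $\cA\cup X'$ is decomposable for every divisible $X'\subseteq X$, including $X'=\emptyset$;
\item $P_i\one_{\cA\cup C^*}\le W^{-790}$ for all $i\ne0$, and $\|\one_{\cA\cup C^*}\|_\far\le n^{-40}$;
\item $f(\cA\cup C^*)\le W^{201}\sum_{T\notin U}f(T)\varphi(T)+\beta_f$ for each given test $f$.
\end{enumerate}
\end{prop}

\begin{proof}
We first describe the structure and then embed it greedily.

Let $\mathbf s_1=k\mathbf e_1$ and $\mathbf s_v=\mathbf e_v-\mathbf e_1$ for $2\le v\le n$. The incidence vector of $S\in V$ is $\sum_{v\in S\cup\{1\}}\mathbf s_v$. A \emph{$v$-wire} is a decomposable family with a partition $Z^+\cup Z^-$ such that the degree vector of $Z^+$ is congruent to $\mathbf s_v$ modulo $(k,\dots,k)$.

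We make wires from random \emph{blocks}. For $v\ne1$, one block suffices. Choose a random $(k-1)$-set $A$ avoiding $1,v$, and random cycles through $A+v$ and $A+1$. Let $Z^+$ consist of $A+v$ and the second cycle without $A+1$. For $v=1$, take one block consisting of a random cycle, of which only a window $T$ belongs to $Z^+$. Then, for each $u\in T\setminus\{1\}$, add a block as for $u$ with its two parts interchanged.

For every power of two $M$, the Bene\v s network~\cite{Ben} is a digraph with $M$ inputs, $M$ outputs, $O(M\log M)$ vertices, and in- and outdegrees at most $2$, in which any inputs can be joined to equally many prescribed outputs by vertex-disjoint paths. For each $v\in[n]$, take such a network with $M=O(|X|+1)$, assign distinct inputs to the members of $X$, and put a $v$-wire on every vertex. Define the following divisible families, called \emph{parts}.
\begin{itemize}
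\item For $S\in X$, take $S$ and the families $Z^-$ of its inputs in the networks $v\in S\cup\{1\}$.
\item For each arc, take $Z^+$ of its tail and $Z^-$ of its head.
\item For $t\le|X|/n$, take the families $Z^+$ of the $t$-th group of $n$ outputs of network $1$ and of the $t$-th group of $k$ outputs of every other network.
\end{itemize}
Each part has at most $n^4$ sets, and each wire is involved in at most four parts. We let $\cA$ be the disjoint union of all wires and of a family $\cA_R$ from Lemma~\ref{lem:private} for each part $R$.

This gives (A1). Indeed, if $X'$ is divisible with $|X'|=tn$, then it uses $tn$ inputs of network $1$ and $tk$ inputs of every other network. Route them to the first $t$ groups of outputs. The corresponding parts partition the union of $X'$ and the wires on the paths. Absorb each of these parts $R$ by $\cA_R$; all other wires and families $\cA_R$ are decomposable by themselves.

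We turn to the embedding. By Lemma~\ref{lem:kernel}, there are constants $D_0<D_1$ such that $P_i\le n^{-100}$ if $d_i>D_0$, and $P_i\le n^{-101-D_0}$ if $d_i>D_1$. The \emph{guard} of a block consists of all sets within distance $D_0$ of it. We add to the tests all rows of all $P_i$ with $i\ne0$, as flat tests when $d_i>D_0$. For $d_i>D_1$ and $S\in V$, we also add the flat test that maps $T$ to the $P_i(S,\cdot)$-measure of the ball of radius $D_0$ around $T$.

First choose the blocks one at a time, including an extra block $C^*$ that is a single cycle and lies in no part. Condition each block on the following: its sets are distinct; it has distance more than $D_0+D_1$ from $X$ and from the earlier blocks; it has distance more than $W^{26}$ from the earlier blocks and the set of $X$ that share a part with it; and $P_i\one_X(S)\le(|X_0|/N)^{1/2}$ for all its sets $S$ and all $i$. Before conditioning, each of its sets takes any value with probability at most $n^2/N$, and two cycles of a block meet with probability $O(n\theta)$. The number of blocks divided by $N$ is negligible by Lemma~\ref{lem:core}. So the conditions hold with probability $1-o(1)$.

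Let $\mathcal Z$ be the union of the blocks. For a flat test $f$, both $f$ and $\Gamma f$ give weight at most $n^{-90}$ to a block. For a centred test, they give weight at most $W^{O(1)}\theta$, by Lemma~\ref{lem:kernel} and~\eqref{eq:Gamma}. The compensators are negligible, so by Lemma~\ref{lem:mart}(ii) we may fix the blocks such that $f(\mathcal Z)$ and $(\Gamma f)(\mathcal Z)$ are $o(\beta_f)$ for all tests.

Now treat the parts $R$ one at a time. Apply Lemma~\ref{lem:private}, letting $Y$ consist of $R$, the blocks involved in $R$, and the sets of earlier families $\cA_{R'}$ in the guards of these blocks. Condition $\cA_R$ on avoiding $X$, all earlier $\cA_{R'}$, and the guards of all other blocks. If $R$ contains a set $S\in X$, also condition on avoiding the sets of $U$ at distance less than $W^{20}$ from $S$. At most four earlier families enter any one guard, so the hypotheses of Lemma~\ref{lem:private} hold. We stop if the condition has probability less than $1/2$.

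Let $\cA'$ be the union of the families $\cA_R$ chosen so far. Each of them is scattered, so Lemma~\ref{lem:mart}(ii) shows that with high probability, at all times and for all tests,
\begin{equation}\label{eq:test}
f(\cA')\le400\sum_{S\in X}\sum_T\Gamma(S,T)f(T)+o(\beta_f),
\end{equation}
where the pairs with $T\in U$ and $d(S,T)<W^{20}$ may be omitted. The pairs with $d(S,T)\ge W^{20}$ contribute a negligible amount, by Lemma~\ref{lem:core}. Together with~\eqref{eq:Gamma} and (U1), this gives the bounds in (A2) and (A3) for $\cA'\cup\mathcal Z$.

It remains to see that we do not stop while~\eqref{eq:test} holds. The condition fails with probability at most $100\sum_{S\in R}\Gamma(S,Y')$, where $Y'$ is the family of forbidden sets outside $Y$. Suppose that $S\in R$ belongs to a block. Then $Y'$ has no set within distance $D_0$ of $S$. For $d_i>D_0$, we have $P_i(S,Y')=O(n^{-50})$. For $X$ this follows from the last condition on the blocks, and for $\cA'$ from that condition and~\eqref{eq:test}. The other guards are not met if $d_i\le D_1$, and are controlled by the added tests otherwise. So these $S$ contribute $O(n^{-42})$ in total. For $S\in X$, the same estimates give $P_i(S,Y')=O(W^{-790})$ for near $i\ne0$ and $P_i(S,Y')=O(n^{-50})$ for far $i$. By~\eqref{eq:Gamma}, its contribution is also $o(1)$.
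\end{proof}

\section{From fractional to exact coverings}\label{sec:round}

The next proposition rounds a fractional decomposition in which a set is finished only by cycles whose other windows are finished later.

\begin{prop}\label{prop:round}
There is a constant $c_0=c_0(\gamma)$ such that the following holds. Suppose $1\le K,s_\star\le W^{O(1)}$ and $X\subseteq V'\subseteq V$. Suppose $\nu_1,\dots,\nu_{s_\star}$ are $(2K,c_0)$-spread marked measures on cycles in $V'$. Let $R_s=1-\sum_{t\le s}\hat\nu_t$, and suppose that $R_{s_\star}$ is non-negative on $X$ and zero on $V'\setminus X$. Suppose further that for every cycle in the support of $\nu_s$,
\begin{enumerate}
\item each unmarked window $T$ has $R_s(T)\ge1/K$;
\item each marked window $T$ has $\hat\nu_s(T)\ge1/K$ and $R_s(T)\ge n^{-2}$ if $\nu_s$ is of the first kind, and $\hat\nu_s(T)\ge1/(nK)$ if it is of the second kind.
\end{enumerate}
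Then there are disjoint cycles in $V'$ that cover $V'\setminus X$.
\end{prop}

\begin{proof}
We split the measures into phases, select cycles at random phase by phase, and repair the very few sets that are missed. All sets in this proof lie in $V'$.

For $S\notin X$, let $s(S)$ be the last $s$ with $\hat\nu_s(S)>0$. By (i) and (ii), $\nu_{s(S)}$ is of the second kind, and $S$ is marked in all its cycles through $S$. The other windows of these cycles lie in $X$ or have a larger value of $s(\cdot)$.

\medskip\noindent\emph{Step 1: Phases.}
Let $\rho=(n^2\Lambda)^{-2s_\star-10}$. From each $\nu_s$, repeatedly split off a tenth of what remains. For the first kind, stop once the remaining fraction is at most $n^{-3}$, and use the remainder as a last portion. For the second kind, stop once it is at most $\rho n^{4(s-s_\star)}$, and discard the remainder. List all portions in order as $\mu_1,\dots,\mu_J$; then $J=W^{O(1)}$. Let $r_j=1-\sum_{i\le j}\hat\mu_i$. We have $\hat\mu_j\le r_{j-1}/10$. If $j$ is the last phase of $\nu_{s(S)}$, then the remainder of this measure dominates the earlier discarded ones at $S$, and so
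\begin{equation}\label{eq:last}
r_j(S)\le2\rho\quad\text{and}\quad\hat\mu_j(S)\ge r_{j-1}(S)/20.
\end{equation}
If $\mu_j=\alpha\nu_s$, then $r_{j-1}\ge\max\{\alpha\hat\nu_s,R_s\}$. We use the first bound for one marked window, if there is one, and the second for all other windows. Then (i), (ii), and~\eqref{eq:spread} give
\begin{equation}\label{eq:pair}
\sum_{C\ni S,T}\frac{\mu_j(C)}{r_{j-1}(S)}\prod_{S'\in(C\cap Y)\setminus\{S\}}\frac2{r_{j-1}(S')}\le\bar P(S,T)\qquad(S\ne T,\ S\in Y,\ |Y|\le n^{c_0}).
\end{equation}
We define $G$ with $H=10^4J$.

\medskip\noindent\emph{Step 2: The process.}
Time runs from $0$ to $J$. At a time $t\in[i-1,i)$, each cycle $E$ \emph{fires} at rate $w_i(E)$, defined below. A set is \emph{free} if it lies in no fired cycle. Let $\kappa_i=i-t$, and $\kappa_j=1$ for $j>i$. Recursively in $j\ge i$, define
\begin{gather*}
u_j(S)=\one[S\text{ is free}]-\sum_{i\le h<j}\kappa_h\hat w_h(S),\qquad w_j(C)=\mu_j(C)\,g_j(C)\prod_{S\in C}v_j(S),\\
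v_j(S)=\frac{u_j(S)}{r_{j-1}(S)}\ \text{ for }j>i,\qquad v_i(S)=\frac{u_i(S)}{r_{i-1}(S)}\exp\Big(\int_{i-1}^t\hat w_i(S)\Big).
\end{gather*}
We define $u_j$ and $v_j$ also for $j=J+1$. The factors $g_j(C)$ are continuous in time and start at~$1$, so initially $v_j=1$ and $w_j=\mu_j$. If $E$ fires, these formulas multiply $v_j(S)$ by a factor $1+\delta_j(S,E)$; let $\delta_j(S,E)=0$ if $S$ is not free. For a family $Y$, let
\[
D_j(Y)=\sum_Ew_i(E)\Big(\prod_{S\in Y}(1+\delta_j(S,E))-1-\sum_{S\in Y}\delta_j(S,E)\Big).
\]
Between firings, $g_j$ follows the equation $\dot g_j(C)=-g_j(C)D_j(C)$.

By induction on $j$, both $v_j(S)$ and $w_j(C)$ are martingales up to time $j$, as long as we stop as below. Indeed, this is clear for $v_i$. If it holds for $v_j$, then $\prod_{S\in Y}v_j(S)$ has relative drift $D_j(Y)$, which $g_j$ cancels for $Y=C$. Finally, in $u_{j+1}$ the drift $-\hat w_i(S)$ of the indicator is cancelled by the decrease of $\kappa_i$.

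We track the quantities
\[
Z_j(S)=\sum_{C\ni S}\frac{\mu_j(C)}{r_{j-1}(S)}\prod_{S'\in C\setminus\{S\}}v_j(S'),
\]
and the corresponding sums $Z_j(S,T)$ over the cycles that also contain $T\ne S$. We \emph{stop} as soon as, for some $j\ge i$, some $g_j(C)$ leaves $(1/2,2)$, some $Z_j(S)$ is $1/100$ away from its initial value, or some $Z_j(S,T)\ge2\bar P(S,T)$.

Before stopping, $\hat w_j\le r_{j-1}v_j/4$. For a free set, $y=r_{i-1}(S)v_i(S)$ thus satisfies $\dot y\le y^2/4$, so $y\le4/3$. It follows that
\begin{equation}\label{eq:basic}
u_{j+1}\ge\tfrac23u_j,\qquad 0\le v_j\le2/r_{j-1},\qquad \hat w_i\le1,\qquad w_j(S,T)\le8u_{j+1}(S)\bar P(S,T).
\end{equation}
In particular, the differential equations have smooth bounded coefficients, and the stopped process is well defined.

\medskip\noindent\emph{Step 3: The effect of one cycle.}
Let $M=\Id+32\bar P$. We claim that $|\delta_j(\cdot,E)|\le M^{j-i}\one_E$ before stopping. We have $\delta_j=-1$ on $E$ for all $j$, and $\delta_i=0$ elsewhere. For a free set $S\notin E$, omitting $E$ from the notation,
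\[
\delta_{j+1}(S)-\delta_j(S)=-\frac{(1+\delta_j(S))\kappa_j}{u_{j+1}(S)}\sum_{C\ni S}w_j(C)\Big(\prod_{T\in C\setminus\{S\}}(1+\delta_j(T))-1\Big).
\]
By induction, the positive values of $\delta_j$ on $C$ sum to at most $G(C,E)\le n\theta\le1$. So the last bracket is at most $2\sum_T|\delta_j(T)|$ in absolute value, and the claim follows from~\eqref{eq:basic}. In particular, $\delta_j\ge-1$ throughout.

By~\eqref{eq:basic}, for every non-negative symmetric matrix $B$,
\begin{equation}\label{eq:var}
\sum_Ew_i(E)B(S,E)B(S',E)\le(BMB)(S,S').
\end{equation}
For numbers $\delta_S\ge-1$ whose positive parts sum to at most $1$, telescoping twice gives $|\prod(1+\delta_S)-1-\sum\delta_S|\le3\sum_{S\ne S'}|\delta_S\delta_{S'}|$. Taking $B=M^J$ in~\eqref{eq:var}, we obtain
\begin{equation}\label{eq:drift}
|D_j(Y)|\le3\sum_{S\ne S'\in Y}G(S,S')\qquad\text{if }G(Y,E)\le1\text{ for all cycles }E.
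\end{equation}

\medskip\noindent\emph{Step 4: With high probability we do not stop.}
If $Y$ is contained in a cycle, then $|D_j(Y)|\le3n\theta$, and $Jn\theta=o(1)$. Hence $g_j=1+o(1)$, and the total drift of $Z_j(S)$ is $o(1)$. When $E$ fires, $Z_j(S)$ changes by at most $(4\bar PM^J)(S,E)\le\theta$. By~\eqref{eq:var}, its predictable quadratic variation is at most $JG(S,S)\le J\theta$. Freedman's inequality bounds the probability that it causes us to stop by $e^{-\lambda}$.

For $Z_j(S,T)$ we use the moment of order $h=n^2$. Let $D=\lceil120/\gamma\rceil$ and $c_0=D+5$. By Lemma~\ref{lem:kernel}, $G\le n^{-12}$ at distances larger than $D/2$. Expand $Z_j(S,T)^h$ as a sum over cycles $C^1,\dots,C^h$. Let $Y^l$ consist of $S$ and all sets within distance $D$ of $C^1\cup\dots\cup C^{l-1}$. Bound the factors $v_j(S')$ with $S'\in C^l\cap Y^l$ by $2/r_{j-1}(S')$. What remains is the product of $v_j$ over $Y=\bigcup_l(C^l\setminus Y^l)$.

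The $h$ subfamilies forming $Y$ have pairwise distance more than $D$. So $G(Y,E)\le2n\theta$ for all $E$, and $|D_j(Y)|\le3hn\theta+1$ by~\eqref{eq:drift}. Therefore the remaining product has expectation at most $1.1^h$ at the minimum of $j$ and the stopping time. Summing over $C^h,\dots,C^1$ in turn by~\eqref{eq:pair}, we obtain $\EE Z_j(S,T)^h\le(1.1\bar P(S,T))^h$. So this quantity causes us to stop with probability at most $0.55^{n^2}$. The union bound completes this step.

\medskip\noindent\emph{Step 5: Repairs.}
At the end of the last phase $j$ of each $\nu_s$ of the second kind, we cover the missed sets by \emph{repair cycles}. This has no influence on the process above. Each repair cycle has a \emph{root}, and $\cF$ denotes the current family of non-root windows of repair cycles. A fired cycle is \emph{kept} if it avoids $\cF$ when it fires.

Consider in turn the sets $S$ with $s(S)=s$ that lie in no kept cycle and no repair cycle. Choose a repair cycle with root $S$ among the cycles through $S$ that avoid $\cF$, with probability proportional to its term in $Z_j(S)$. Its other windows are free and lie in $X$ or are finished later, and no later phase uses $S$. Thus the kept cycles and repair cycles are pairwise disjoint. If all repairs are possible, they cover $V'\setminus X$.

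We halt the repairs if $\bar P(S,\cF)>1/1000$ for some $S$. Until then, \eqref{eq:last} shows that the available terms of $Z_j(S)$ sum to at least $1/35$. So the repair is possible, and it uses any given $T\ne S$ with probability at most $70\bar P(S,T)$.

Let $\cF_s$ be the family $\cF$ after $\nu_s$ has been treated. Each root for $\nu_s$ lies in one of two families. The family $O_s$ consists of the sets with $s(S)=s$ that are free at time $j$. The family $B_s$ consists of the windows of cycles fired by then and not kept, excluding the windows that lay in $\cF$ at the time of firing.

Let $Y$ be a family of at most $\lambda$ sets with $s(S)=s$. At time $j$, the function $u_{j+1}$ is the indicator of being free. By~\eqref{eq:last} and~\eqref{eq:drift}, the probability that we reach time $j$ and $Y\subseteq O_s$ is at most $(2\rho e^{3J\lambda\theta})^{|Y|}\le(3\rho)^{|Y|}$. Let $f\ge0$ be bounded by a row of $G$. Taking the moment of order $\lambda$ for the first bound below, and using Lemma~\ref{lem:mart}(ii) and~\eqref{eq:basic} for the others, each of
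\begin{gather*}
f(O_s)\le9\rho f(V)+3\lambda\theta,\qquad f(B_s)\le16J(\bar Pf)(\cF_{s-1})+\lambda\theta,\\
f(\cF_s\setminus\cF_{s-1})\le140(\bar Pf)(O_s\cup B_s)+\lambda\theta
\end{gather*}
fails with probability at most $e^{-\lambda}$. Let $Q=\Id+2240J\bar P^2$. With high probability, these bounds hold for all $s$ and all rows of $Q^l\bar P$ and $Q^l\bar P^2$ with $l\le s_\star$, which are bounded by rows of $G$. For a row $f$ of $Q^l\bar P$, the choice of $\rho$ then gives
\[
f(\cF_s)\le(Qf)(\cF_{s-1})+O(\lambda\theta).
\]
Iterating, we obtain $\bar P(S,\cF)=O(s_\star\lambda\theta)=o(1)$ for all $S$ at all times. Hence the repairs never halt.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to complete the stages to an exact fractional decomposition that avoids the absorber.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c_0$ from Proposition~\ref{prop:round} and $\eta$ from Proposition~\ref{prop:U}, and let $K=W^{29}/\eta$. Fix a sufficiently large $\Lambda=\exp(W^{O(1)})$. Let $U$ be given by Proposition~\ref{prop:U} with $2K$ in place of $K$, and let $X=U\cap X_0$.

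We apply Proposition~\ref{prop:abs} with the following tests for each stage $\nu$. For each target $S$ of $\nu^U$, take the function mapping $T\ne S$ to the $\nu^U$-probability that $T\in C$, given that $S$ is marked. It is centred by (U2) and (U3). For each $S\in V$ and each far $i$, take the flat test $T\mapsto\sum_{C\ni T}\nu^U(C)P_i(S,C)$. For all these tests, the sum in (A3) is negligible: it vanishes for non-initial stages, and otherwise (U5) applies.

We obtain $\cA$ and $C^*$, and by symmetry we may assume $F\subseteq C^*$. Let $\cA^*=\cA\cup F$ and $V'=V\setminus\cA^*$. Note that $\one_{V'}$ is regular.

Restrict all measures $\nu^U$ and $\nu^-$ to the cycles in $V'$. By the first tests, each target in $V'$ retains at least half of the weight in (U3). The load lost by any one measure is regular and at most $W^{-300}$. It has $\|\cdot\|_\far$-norm at most $n^{-39}$, by the second tests for $\nu^U$ and by (A2) for $\nu^-$. So by Lemma~\ref{lem:route}, its $\|\cdot\|_*$-norm is at most $W^{-98}$. By (U4) and Lemma~\ref{lem:route}, the same bound holds for $\hat\nu^U-\hat\nu$, and by Lemma~\ref{lem:stage}(iv) it holds for $\hat\nu+\hat\nu^-$. Hence the total load $e$ of all the restricted measures is regular, vanishes on $\cA^*$, and satisfies $\|e\|_\infty,\|e\|_*\le W^{-70}$.

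We now fill the remaining capacity. Let $e_1=-e$. Suppose that $e_i$ is regular, vanishes on $\cA^*$, and satisfies $\|e_i\|_\infty,\|e_i\|_*\le2^{-i}/100$. Lemma~\ref{lem:tilt} yields a measure with load $2^{-i}+e_i$. Restrict it to the cycles in $V'$, and write the resulting load as
\[
2^{-i}\one_{V'}+e_i-e_{i+1}.
\]
Then $e_{i+1}$ is regular, vanishes on $\cA^*$, and satisfies $0\le e_{i+1}\le2^{3-i}P\one_{\cA^*}$. By (A2), we have $\|P\one_{\cA^*}\|_\infty\le W^{-700}$ and $\|P\one_{\cA^*}\|_\far\le n^{-39}$. So Lemma~\ref{lem:route} shows that the induction continues. The sum of all these restricted measures has load $\one_{V'}-e$.

Let $\nu_1$ be this sum together with all restricted measures $\nu^-$, regarded as a measure of the first kind without marks. It is $(2K,c_0)$-spread by Lemmas~\ref{lem:tilt} and~\ref{lem:spread}. Let $\nu_2,\dots,\nu_{s_\star}$ be the restricted measures $\nu^U$ in their order, omitting the closing stages. Together with the closing stages, they have total load exactly $1$ on $V'$. The closing stages only use sets of $X$, by Lemma~\ref{lem:rearr}.

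We check the remaining hypotheses of Proposition~\ref{prop:round}. A target in $V'$ has load at least $1/K$ in a stage of the first kind, and at least $1/(nK)\ge n^{-2}$ in a stage of the second kind. Marked windows are targets, and each non-closing stage of the first kind is followed by one of the second kind with the same targets. This gives (ii). For (i), it suffices that every unmarked window is a target of a later stage of the first kind, possibly a closing one. For $\nu_1$, the first initial stage has this property. The unmarked windows of the initial stages lie in $U$ and have a type in $\Omega_1$ for some colouring, so they are such targets too. For all other stages, this is Lemma~\ref{lem:rearr}(iii).

We thus obtain disjoint cycles in $V'$ whose complement in $V'$ is a family $X'\subseteq X$. This family is regular, and its size is congruent to $N-|F|\equiv0$ modulo $n$. So it is divisible, and $\cA\cup X'$ is decomposable by (A1). This completes the decomposition of $K_n^{(k)}-F$.
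\end{proof}

\section{Concluding remarks}

We have proved the wreath conjecture for large $n$ and $\min\{k,n-k\}\ge n^\gamma$. This is not the full conjecture: the argument says nothing about small $n$, or about $k$ growing more slowly than every power of $n$. We use the lower bound on $k$ to fit many long runs of colours into one window, and in Lemma~\ref{lem:kernel}, where powers of $k$ compensate for small powers of $n$.

Theorem~\ref{thm:ham} leaves out $k=n/2$. There the edges of a Hamilton cycle come in complementary pairs, so it seems natural to run the argument on such pairs. We have not carried this out.

Finally, the results for fixed $k$ extend to regular hypergraphs of very large minimum codegree~\cite{FL,Bah}, and approximately to Dirac hypergraphs~\cite{JKS}. It would be interesting to find the right analogues when $k$ is linear in $n$.

\end{document}
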